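\documentclass{amsart}
\usepackage{amssymb}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\dd}[1]{\d^2#1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\inn}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{definition}{\par\medskip\noindent{\bf Definition.}}{\par\medskip}

\title[Finitely many critical values]{The eigenvalue density of random normal matrices has finitely many critical values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Elbau and Felder showed that, for small area and a single non-degenerate
minimum of the potential, the eigenvalues of random normal matrices fill the
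interior of a smooth curve. We remove these assumptions. Until the
eigenvalues reach the cut-off, they fill finitely many disjoint analytic
Jordan domains, except at finitely many values of the area. The number of
these values is bounded in terms of the degree of the potential. Finiteness
also holds for the outer boundary for real analytic, strictly subharmonic
potentials.
\end{abstract}
\maketitle

\section{Introduction}
The work of P.~Wiegmann, A.~Zabrodin and their collaborators
\cite{WZ,KKMWZ} relates conformal mappings to random normal $N\times N$
matrices with distribution
\begin{equation}\label{e-pm}
Z_N^{-1}\exp\{-(N/t)\tr Q(M)\}\d M,
\end{equation}
where
\begin{equation}\label{e-Q}
Q(z)=|z|^2-p(z)-\overline{p(z)},\qquad p(z)=t_1z+\dots+t_{n+1}z^{n+1}.
\end{equation}
For large $N$ the eigenvalues should fill a domain of area $\pi t$ whose
boundary $\gamma$ has exterior harmonic moments
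$\frac1{2\pi\i j}\oint_\gamma\bar zz^{-j}\d z=t_j$. P.~Elbau and G.~Felder
\cite{EF} turned this into a theorem. They confine the spectrum to a compact
set $D$ and assume that $Q$ has a single, non-degenerate absolute minimum in
$D$, at the origin. They then prove that for small $t$ the boundary is a
simple \emph{polynomial curve}, the image of $|w|=1$ under
$h(w)=rw+\sum_{j=0}^na_jw^{-j}$. They close by asking what happens for
several minima and for larger $t$.

Much is now known for a fixed value of $t$. The support $D_t$ of the limiting
density, called the droplet, is determined by an obstacle problem \cite{HM}.
By Sakai's theorem \cite{S} its boundary is analytic apart from cusps and
double points, and such singularities do occur \cite{AKMW}. Sharp bounds on
the number of components are given in \cite{LM}.

Less is known about the set of those $t$ for which singularities are present.
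For monotone families of planar obstacle problems it has measure zero
\cite{M,FRS}. The best estimate we know of is due to Figalli, Ros-Oton and
Serra \cite[Theorem 1.2]{FRS}: the singular times of a planar Hele-Shaw flow
have Hausdorff dimension at most $1/4$. The flow near singularities other
than collisions is described in \cite{CKM}. Entov and Etingof \cite{EE} show
that droplets shrink to the absolute minima of the potential, and compute the
limiting shape of a droplet contracting to a degenerate minimum. They also
remark, without giving a proof, that the topology changes only finitely often.

Here we prove that there are only finitely many singular values of $t$,
whether or not the topology changes at them, and that their number is bounded
in terms of $n$ alone. Analytic Jordan curves are always understood to be free
of singular points.

\begin{thm}\label{t-main}
For each $n\ge1$ there is a number $C(n)$ with the following property. Let $D$
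be the closure of a bounded open set, and suppose that the potential
\eqref{e-Q} attains its minimum over $D$ only at interior points. Then
$T=\sup\{t\mid D_t\subset\inn D\}$ is positive, and there is a set
$\Sigma\subset(0,T)$ of at most $C(n)$ critical values such that:
\begin{enumerate}
\item[(i)] For $t\in(0,T)\setminus\Sigma$, the expected eigenvalue density of
\eqref{e-pm}, with spectrum in $D$, converges as $N\to\infty$ to the uniform
distribution on $D_t$, and $D_t$ is a finite union of disjoint closed domains,
each bounded by an analytic Jordan curve.
\item[(ii)] The number of these domains is constant on each interval of
$(0,T)\setminus\Sigma$. On the first interval $(0,\delta)$ it is the number of
absolute minima of $Q$ in $D$, degenerate or not, and each domain has one of
them in its interior.
\item[(iii)] If there is only one domain, its boundary is a polynomial curve.
If $0$ is the only absolute minimum and $t<\delta$, then $\partial D_t$ is the
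only analytic Jordan curve in $\inn D$ that encircles $0$, encloses area
$\pi t$ and has exterior harmonic moments $t_1,\dots,t_{n+1},0,\dots$ For
small $t$ it is the only such curve in $\C$.
\end{enumerate}
\end{thm}

This contains the main theorem of \cite{EF}. For $\deg p\ge3$, small curves
as in (iii) exist only if the origin is a local minimum, see
Proposition~\ref{p-converse}. The finiteness does not depend on the algebraic
form of $Q$:

\begin{thm}\label{t-analytic}
Let $D$ be the closure of a bounded open set. Let $Q$ be continuous on $D$,
and real analytic with $\Delta Q>0$ in $\inn D$. If $D_\tau\subset\inn D$,
then for all but finitely many $t\in(0,\tau]$ the unbounded component $O_t$ of
$\C\setminus D_t$ is bounded by finitely many disjoint analytic Jordan curves,
and the variational inequality of the equilibrium measure is strict on
$D\cap O_t$.
\end{thm}

This is a planar counterpart of the generic regularity theorem of Kuijlaars
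and McLaughlin \cite{KM} for hermitian matrices. The same argument replaces
the dimension bound of \cite{FRS} by local finiteness, see
Section~\ref{s-families}.

The main step is a Legendre transform which, near a singular point, turns the
obstacle problem exactly into a thin obstacle problem and preserves the order
of solutions. Hodograph maps for the planar obstacle problem go back to
\cite{LS,CR}, and the description of a single free boundary that we obtain on
the way is essentially Sakai's. The thin problem is known to appear in the
blow-up limit at singular points \cite{FS}, and planar Bernoulli problems are
reduced to thin problems by hodograph transforms in \cite{DSV}.

Section 2 collects known facts on equilibrium measures and on the obstacle
problem. The transform is constructed in Section 3. In Section 4 we use it to
show that singular points of distinct ordered solutions cannot accumulate.
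Theorem~\ref{t-analytic} follows in Section 5 and Theorem~\ref{t-main} in
Section 6. Section 7 lists some open questions.

\section{The equilibrium measure}
Let $D$ and $Q$ be as in the first two sentences of
Theorem~\ref{t-analytic}, and put
$f=\partial\bar\partial Q=\frac14\Delta Q$. We write $z=x+\i y$, and $B_r$ for
the open disk of radius $r$ about $0$. The equilibrium measure $\mu_t$ is the
unique minimizer of
\[ \int Q\d\mu+\iint\log|z-\zeta|^{-1}\d\mu(z)\d\mu(\zeta) \]
among positive measures of mass $t$ on $D$, and $D_t$ is its support. The
expected eigenvalue density converges weakly to $\mu_t/t$
\cite[Theorem 4.1]{EF}.

\subsection{Dependence on the mass}
We use the following facts, see \cite[Chapters I and IV]{ST},
\cite[Section 4]{HM} and \cite[Corollary 3.5]{EF}.
\begin{enumerate}
\item[(P1)] For a suitable constant $c_t$, the function
$\hat Q_t(z)=c_t+2\int\log|z-\zeta|\d\mu_t(\zeta)$ is the largest subharmonic
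function on $\C$ which is at most $Q$ quasi-everywhere on $D$ and at most
$2t\log|z|+\Ord(1)$ at infinity. On $D_t$ we have $\hat Q_t\ge Q$.
\item[(P2)] A measure $\mu$ on $D$ of mass $t$ and finite energy equals
$\mu_t$ if $Q(z)-2\int\log|z-\zeta|\d\mu(\zeta)$ attains its minimum over $D$
at every point of the support of $\mu$.
\item[(P3)] If $s<t$, then $\mu_s\le\mu_t$.
\item[(P4)] If $D_t\subset\inn D$, then $\d\mu_t=\pi^{-1}f\chi_{D_t}\dd z$. In
particular $\hat Q_t\in C^1(\C)$.
\end{enumerate}
Set $u_t=Q-\hat Q_t$. If $D_t\subset\inn D$, then $u_t\ge0$ on all of $D$ by
continuity. This is the variational inequality of Theorem~\ref{t-analytic}.
The coincidence set $K_t=\{z\in D\mid u_t(z)=0\}$ then contains $D_t$.

\begin{lemma}\label{l-mass}
We have $\hat Q_t\ge\min_DQ$, and $\hat Q_t\to\min_DQ$ uniformly on $D$ as
$t\to0$. If $D_\tau\subset\inn D$, then $t\mapsto u_t\in C(D)$ is continuous
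on $(0,\tau]$, and for $s<t\le\tau$ the function $\hat Q_t-\hat Q_s$ is
non-negative on $\C$, harmonic off $D_t$ and positive on $O_t$.
\end{lemma}
\begin{proof}
The constant $\min_DQ$ competes in (P1). Given $\eps>0$, choose a closed disk
in $\inn D$, with center $z_1$ and radius $\rho$, on which
$Q\le\min_DQ+\eps$. The maximum principle gives
$\hat Q_t\le\min_DQ+\eps+2t\log^+(|z-z_1|/\rho)$, which proves the first
statement. By (P1), $\hat Q_t(z)$ is non-decreasing and concave in $t$, hence
continuous in $t$. The continuity is uniform on $D$ by Dini's theorem.
Finally, $\hat Q_t-\hat Q_s$ is harmonic off $D_t$ by (P3) and tends to
infinity at infinity, so it has no zero in $O_t$.
\end{proof}

\subsection{The obstacle problem}
\begin{definition}
Let $f>0$ be real analytic on an open set $U\subset\C$. A \emph{solution} is a
function $u\in C^1(U)$ with $u\ge0$ and
$\partial\bar\partial u=f\chi_{\{u>0\}}$ in the sense of distributions. We
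write $\Omega=\{u>0\}$ and $K=\{u=0\}$. The \emph{free boundary} is
$U\cap\partial\Omega$.
\end{definition}

If $D_t\subset\inn D$, then $u_t$ is a solution on $\inn D$. This follows from
(P4), because on $\inn D\setminus D_t$ the function $u_t$ is analytic with
positive Laplacian, so that its zeros there form a null set.

The next two statements are classical \cite{C1,C2,KN}. For non-constant $f$
see also \cite{M,FGS}.
\begin{enumerate}
\item[(O1)] Solutions are locally $C^{1,1}$, with bounds depending only on $f$
and on local bounds for $u$. They are non-degenerate: on a disk in $U$ of
radius $r$ centered in $\overline\Omega$, we have $\sup u\ge r^2\inf f$. A
locally uniform limit of solutions is a solution, and the gradients converge
locally uniformly.
\item[(O2)] At a free boundary point $z_0$, the functions
$u(z_0+rz)/(r^2f(z_0))$ converge locally uniformly as $r\to0$. After a
rotation the limit is either $2\max(y,0)^2$ or
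\begin{equation}\label{e-P}
P(z)=ax^2+(2-a)y^2,\qquad 0\le a\le1.
\end{equation}
In the first case $z_0$ is called \emph{regular}. The free boundary near $z_0$
is then an analytic arc with $K$ on one side and $\Omega$ on the other. In the
second case $z_0$ is called \emph{singular}, and $K$ has density zero at
$z_0$.
\end{enumerate}
Regular points are stable. We recall Caffarelli's argument for this.

\begin{lemma}\label{l-stable}
Let $u_j\to u$ be solutions converging locally uniformly. Each regular point
of $u$ is the center of arbitrarily small squares with the following property:
in coordinates in which the square is $|x|,|y|<\frac14$, the zero sets in it
of $u$, and of $u_j$ for large $j$, have the form $\{y\le\varphi(x)\}$ with
$\varphi$ Lipschitz and $|\varphi|\le\frac18$. Consequently, if $z_j$ is a
singular point of $u_j$ and $z_j\to z_0\in U$, then $z_0$ is a singular point
of $u$.
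\end{lemma}
\begin{proof}
After rescaling, $|f-1|+|\nabla f|\le\eps$ on $\bar B_1$, and each of the
solutions $v$ in question is within $\eps$ of $2\max(y,0)^2$ in
$C^1(\bar B_1)$. Let $e$ be a unit vector with $\IM e\ge\frac12$, and let
$z_1\in B_{1/2}$ with $v(z_1)>0$. For small $\eps$ the function
$\partial_ev-v+\frac12|z-z_1|^2$ has Laplacian $4\partial_ef-4f+2<0$ in
$\{v>0\}\cap B_1$. It is non-negative on the free boundary and at least
$\frac18-2\eps$ on $\partial B_1$. Hence $\partial_ev(z_1)\ge0$. So $v$ is
monotone in a cone of directions in $B_{1/2}$. There it is positive for
$y>\sqrt\eps$ and, by non-degeneracy, zero for $y<-2\sqrt\eps$. This gives the
first statement.

In the second, $z_0$ is a free boundary point of $u$ by non-degeneracy. It is
not regular, since a Lipschitz subgraph has no points of density zero.
\end{proof}

\section{A Legendre transform at singular points}\label{s-transform}
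Fix $M>0$ and $P$ as in \eqref{e-P}, and put $\kappa=1-a/2\in[\frac12,1]$. In
this section all constants depend only on $M$, and $\eps$ is sufficiently
small in terms of $M$. We assume that $f(x,y)$ extends holomorphically to the
polydisk of radius $4$ in $\C^2$, with $|f-1|\le\eps$ there.

\begin{definition}
A solution $u$ on a neighborhood of $\bar B_1$ is \emph{normalized} if it has
a singular point in $B_{1/4}$ and if, on $\bar B_1$, its gradient is
$M$-Lipschitz and $|u-P|+|\nabla(u-P)|\le\eps$.
\end{definition}

Let $u$ be normalized. We regard $K$ and $\Omega$ as subsets of $\bar B_1$.
With $F(X,Y)=\int_0^Yf(X,s)\d s$, define for $|z|\le1$ and $|\xi|\le2$
\[ \Phi(z,\xi)=u(z)-4\IM\int_x^\xi F\big(s,\i(s-z)\big)\d s. \]
At the lower limit the integrand equals $F(x,y)$, which is real. So the
variation of this limit does not contribute, and
\begin{equation}\label{e-H}
H(z,\xi):=\partial_z\Phi=\partial u(z)+2\int_x^\xi f\big(s,\i(s-z)\big)\d s
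=2(\xi-\kappa z)+\Ord(\eps).
\end{equation}
The transform of $u$ will be the critical value of $\Phi(\cdot,\xi)$.

\subsection{The hodograph map}
By Rouch\'e's theorem $H(z,\cdot)$ has a unique zero $X(z)$, and
$X(z)=\kappa z+\Ord(\eps)$. Since $\partial_\xi H=2+\Ord(\eps)$ and $H$ is
Lipschitz in $z$, the map $X$ is Lipschitz. Put $Y=\i(X-z)$, so that
$z=X+\i Y$. On $K$ we have $\partial u=0$, hence $X=x$ and $Y=y$. On $\Omega$
we have $\bar\partial_zH=f(x,y)-f(x,y)=0$, hence $X$ and $Y$ are holomorphic
there.

\begin{lemma}\label{l-inverse}
Each $\xi\in B_{1/3}\setminus\R$ has exactly one preimage $Z(\xi)$ under $X$,
and $Z$ is holomorphic. Every $z\in\overline\Omega$ with $|X(z)|<\frac13$ is a
limit of points $Z(\xi_k)$ with $\xi_k\to X(z)$.
\end{lemma}
\begin{proof}
The curve $X(\partial B_1)$ avoids $\bar B_{1/3}$ and winds once around it.
Suppose $X$ were equal to a constant in $B_{1/3}$ on a component of
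$\Omega\cap B_1$. The closure of this component would miss $\partial B_1$, so
the positive subharmonic function $u$ would vanish on its whole boundary. This
is impossible. Thus $X$ is open, with discrete fibers, on
$\Omega\cap X^{-1}(B_{1/3})$.

The preimages of a non-real $\xi$ form a compact subset of $\Omega\cap B_1$,
so they are finite in number. Their multiplicities are positive and add up to
the winding number $1$. The last statement follows because $X$ is open.
\end{proof}

Write $Z(\xi)=\xi+\i\eta(\xi)$, that is, $\eta=Y\circ Z$. Since
$Z(\xi)=\xi/\kappa+\Ord(\eps)$, we have $|\eta|<\frac12$. With the notation
$\eta^*(\xi)=\overline{\eta(\bar\xi)}$, set
\[ \alpha=\tfrac12(\eta+\eta^*),\qquad g=\tfrac12(\eta-\eta^*),\qquad
\beta=g^2. \]
Subscripts $\pm$ denote limits on the real axis from above and below.

\begin{proposition}\label{p-quadratic}
The functions $\alpha$ and $\beta$ extend holomorphically to $B_{1/3}$ and are
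real on the real axis. The function $\eta$ is continuous up to the real axis
from either side, and for real $x$ with $|x|<\frac13$:
\begin{enumerate}
\item[(i)] if $\beta(x)\le0$, then $\eta_+(x)=\eta_-(x)$;
\item[(ii)] if $\beta(x)>0$, then $\eta_\pm(x)=\alpha(x)\pm\sqrt{\beta(x)}$,
and $K$ contains the segment from $Z_-(x)$ to $Z_+(x)$;
\item[(iii)] if $z=x+\i y\in B_1$ is singular, then $\beta(x)=\beta'(x)=0$ and
$Z_\pm(x)=z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\psi\in C_c^\infty(B_{1/3})$ and $k\in\{1,2\}$. The function $\psi(X)Y^k$
is Lipschitz with compact support in $B_1$, so
$\int\d(\psi(X)Y^k)\wedge\d X=0$. On $\Omega$ the integrand is
$Y^k(\bar\partial\psi)(X)\d\bar X\wedge\d X$. Almost everywhere on $K$ it is
$\psi(x)ky^{k-1}\d y\wedge\d x$. Changing variables by Lemma~\ref{l-inverse},
we obtain
\begin{equation}\label{e-stokes}
2\i\int\eta^k\,\bar\partial\psi\dd\xi=\int_K\psi(x)\,ky^{k-1}\dd z.
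\end{equation}
Apply this to $\psi^*$ and take complex conjugates. The right side is
unchanged, while the left side becomes
$-2\i\int(\eta^*)^k\bar\partial\psi\dd\xi$. By Weyl's lemma,
$\eta^k+(\eta^*)^k$ is therefore holomorphic on $B_{1/3}$. So are $\alpha$ and
$\beta=\frac12(\eta^2+(\eta^*)^2)-\alpha^2$, and both are invariant under $*$.

On each half disk, $g$ is a holomorphic square root of $\beta$. It is thus
continuous up to the axis, and $g^*=-g$ gives $g_-=-\overline{g_+}$. Hence
$\eta_+-\eta_-=2\RE g_+$, which proves (i).

Let $K^x=\{y\mid x+\i y\in K\}$. For $k=1$, Green's formula turns the left
side of \eqref{e-stokes} into $\int(\eta_+-\eta_-)\psi\d x$. So $2\RE g_+(x)$
is the length of $K^x$ for almost every $x$. In particular $\RE g_+\ge0$,
which gives the formula in (ii). The slice $K^x$ does not reach
$\partial B_1$, where $|X|>\frac13$. Its boundary points are therefore free
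boundary points, and by Lemma~\ref{l-inverse} they belong to
$\{\eta_+(x),\eta_-(x)\}$. It follows that $K^x=[\eta_-(x),\eta_+(x)]$ for
almost every $x$ with $\beta(x)>0$. As $K$ is closed, (ii) follows.

In (iii), Lemma~\ref{l-inverse} shows that $y$ is one of the numbers
$\eta_\pm(x)$. Since $y$ is real, $\beta(x)\ge0$. If $\beta(x)>0$ or
$\beta'(x)\ne0$, then by (ii) the lower density of $K$ at $z$ is at least
$\frac12$, contrary to (O2).
\end{proof}

\subsection{The transform}
For $\xi\in B_{1/3}\setminus\R$ set $L(\xi)=\Phi(Z(\xi),\xi)$. As $Z(\xi)$ is a
critical point,
\begin{equation}\label{e-dL}
\d L=-4\IM\big(F(\xi,\eta(\xi))\d\xi\big).
\end{equation}
So $L$ is harmonic on each half disk and $C^1$ up to the axis from either
side. Writing $\xi=\xi_1+\i\xi_2$, we have
$\Phi=P(z)-4y\xi_2-2(\xi_1-x)^2+2\xi_2^2+\Ord(\eps)$. Inserting
$z=\xi/\kappa+\Ord(\eps)$ gives
\begin{equation}\label{e-Lapprox}
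L(\xi)=\frac a\kappa\RE\xi^2+\Ord(\eps).
\end{equation}

\begin{lemma}\label{l-L}
The function $L$ extends continuously to $B_{1/3}$. At a real point $x$ with
$\beta(x)\le0$ it is differentiable. If $\beta(x)>0$, then $L(x)=0$ and
$(\partial_{\xi_2}L)_+<(\partial_{\xi_2}L)_-$ at $x$. If $x+\i y\in B_{1/4}$
is singular, then $L(x)=0$.
\end{lemma}
\begin{proof}
By Proposition~\ref{p-quadratic}, the numbers $\eta_\pm(x)$ are equal or both
real. So $L_+$ and $L_-$ have the same derivative along the axis. Whenever
$Z_\pm(x)$ is a point $x+\i y$ of $K$, we have $L_\pm(x)=u(x+\i y)=0$. This
applies to both signs at a singular point, and one exists by assumption. Hence
$L_+=L_-$. It also applies when $\beta(x)>0$. The remaining statements follow
from \eqref{e-dL}, since $\partial_{\xi_2}L=-4\RE F(\xi,\eta)$ and
$F(x,\cdot)$ is increasing on the real axis.
\end{proof}

\subsection{Preservation of order}
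\begin{proposition}\label{p-order}
Let $u_1,u_2$ be normalized solutions for the same $f$ and $P$, with
transforms $L_1,L_2$. If $u_1\ge u_2$ on $\bar B_1$, then $L_1\ge L_2$ on
$B_{1/5}$. If $L_1=L_2$ on $B_{1/5}$, then $u_1=u_2$ on $B_{1/6}$.
\end{proposition}
\begin{proof}
We use the following observation twice, on the line and in the plane. Let
$v\ge-C\eps$ be continuous on $|\xi-\xi_0|\le\frac1{20}$, with $v(\xi_0)<0$.
Then the minimum of
\[ v(\xi)+\frac1{4C}|\xi-\xi_0|^2 \]
is negative, and for small $\eps$ it is attained at an interior point $\xi'$.
It is impossible that $v$ is differentiable at $\xi'$ and satisfies
$v\ge-C|\nabla v|^2$ there. For then $|\nabla v(\xi')|=|\xi'-\xi_0|/(2C)$, and
the minimum would be non-negative.

We first show that the transform of any normalized solution is non-negative on
$(-\frac14,\frac14)$. Let $\xi$ be real and $x+\i y=Z_+(\xi)$, so that
$\xi-x=\IM\eta_+$. For real $s$ we have $|\IM F(s,y+\i(s-x))|\le2|s-x|$. Since
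$u\ge0$, this gives $L(\xi)\ge-4(\IM\eta_+)^2$. The derivative along the axis
satisfies $|L'(\xi)|=4|\IM F(\xi,\eta_+)|\ge2|\IM\eta_+|$. Thus
$L\ge-(L')^2$ on the axis. By \eqref{e-Lapprox} the observation applies, and
$L\ge0$ on $(-\frac14,\frac14)$.

Now let $v=L_1-L_2$, which is $\Ord(\eps)$ by \eqref{e-Lapprox}. The gradient
of $\Phi_2(\cdot,\xi)$ is Lipschitz and vanishes at $Z_2(\xi)$. Since
$\Phi_1\ge\Phi_2$,
\[ L_1(\xi)\ge\Phi_2(Z_1(\xi),\xi)\ge L_2(\xi)-C|Z_1(\xi)-Z_2(\xi)|^2. \]
On the other hand, by \eqref{e-dL},
\begin{equation}\label{e-grad}
|\nabla v|=4|F(\xi,\eta_1)-F(\xi,\eta_2)|\ge2|Z_1-Z_2|.
\end{equation}
So $v\ge-C|\nabla v|^2$ off the axis, and also on the axis for the one-sided
gradients.

Suppose that $v(\xi_0)<0$ for some $\xi_0\in B_{1/5}$, and let
$\xi'\in B_{1/4}$ be as above. Then $v(\xi')<0$ and $v$ is not differentiable
at $\xi'$, so $\xi'$ is real. If $\beta_2(\xi')>0$, then
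$v(\xi')=L_1(\xi')\ge0$, a contradiction. Hence $L_2$ is differentiable at
$\xi'$ and $L_1$ is not. By Lemma~\ref{l-L},
$(\partial_{\xi_2}v)_+<(\partial_{\xi_2}v)_-$ at $\xi'$. This cannot happen at
a minimum of the sum of $v$ and a smooth function.

If $L_1=L_2$ on $B_{1/5}$, then $Z_1=Z_2$ there by \eqref{e-grad}. By the
definition of $L$ it follows that $u_1=u_2$ on $Z_1(B_{1/5}\setminus\R)$. By
Lemma~\ref{l-inverse}, the closure of this set contains every point of
$B_{1/6}$ at which $u_1$ or $u_2$ is positive.
\end{proof}

\section{Singular points of ordered solutions}
Both theorems of the introduction rest on the following local statement.

\begin{thm}\label{t-local}
Let $u_j\to u$ be solutions on $U$ converging locally uniformly, and suppose
that for each $j$ either $u_j\ge u$ or $u_j\le u$. Suppose that $z_j$ is a
singular point of $u_j$ and that $z_j\to z_0\in U$. Then there is a
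neighborhood of $z_0$ on which $u_j=u$ for all large $j$.
\end{thm}

We prove its analogue for the thin obstacle problem and then transfer it by
the transform.

\subsection{The thin problem}
\begin{definition}
A \emph{thin solution} on $B_\rho$, $\rho\le\infty$, is a function $W$ on the
upper half disk, $C^1$ up to the diameter, with $\d W=-\IM(G\d\xi)$ for a
holomorphic function $G$, subject to the following conditions. The square
$b=G^2$ extends holomorphically to $B_\rho$. On the diameter, $b$ is real,
$\RE G\ge0$, and $W=0$ wherever $b>0$. A real point $x$ is \emph{degenerate}
if $W(x)=b(x)=b'(x)=0$.
\end{definition}

Note that $\partial_{\xi_1}W=-\IM G$ and $\partial_{\xi_2}W=-\RE G$. Let
$\Lambda$ be the closure of $\{x\in\R\mid b(x)>0\}$. Then
$W=\partial_{\xi_1}W=0$ on $\Lambda$, and $\partial_{\xi_2}W=0$ on the rest of
the diameter. So the even extension of $W$ is harmonic off $\Lambda$.

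\begin{proposition}\label{p-thin}
Let $W$ and $W_j$ be thin solutions on $B_\rho$, with $b_j\to b$ locally
uniformly, such that no difference $W_j-W$ changes sign. Suppose that $0$ is
degenerate for $W$, that $x_j$ is degenerate for $W_j$, and that $x_j\to0$.
Then $W_j=W$ for all large $j$.
\end{proposition}
\begin{proof}
Suppose, after passing to a subsequence, that $W_j\ne W$ for all $j$. By
Hopf's lemma, $W_j-W$ cannot vanish together with its gradient at a real
point. Hence $x_j\ne0$ and $W\not\equiv0$. So $b(\xi)=c\xi^m+\cdots$ with
$c\ne0$ and $m\ge2$. Put $\lambda=1+m/2\ge2$.

\emph{Rescaling.} By Hurwitz's theorem, exactly $m$ zeros of $b_j$, counted
with multiplicity, tend to $0$. Let $\ell_j\ge|x_j|>0$ be their largest
modulus. Along a subsequence, $\ell_j^{-m}b_j(\ell_j\zeta)$ converges locally
uniformly to a polynomial $b_\infty(\zeta)$ with leading term $c\zeta^m$. It
has a zero on the unit circle, and a multiple zero at the real point
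$x_\infty=\lim x_j/\ell_j$.

Along a further subsequence, the square roots $\ell_j^{-m/2}G_j(\ell_j\zeta)$
converge in the upper half plane to a function $G_\infty$. The convergence is
locally uniform up to the axis: near a real zero of $b_\infty$ these functions
are uniformly small, and near any other real point they are branches of the
square root of a convergent sequence without zeros. Since $W_j(x_j)=0$, the
functions $\ell_j^{-\lambda}W_j(\ell_j\zeta)$ converge to a thin solution
$W_\infty$ on $\C$, for which $x_\infty$ is degenerate. Likewise,
$\ell_j^{-\lambda}W(\ell_j\zeta)$ converges to a thin solution $W_0$ with
$b_0=c\zeta^m$, which is homogeneous of degree $\lambda$.

Extend $W_\infty$ and $W_0$ evenly. For a suitable sign,
$v=\pm(W_\infty-W_0)\ge0$. Consider
\[ \Psi=\lambda v-\zeta\cdot\nabla v
=\pm(\lambda W_\infty-\zeta\cdot\nabla W_\infty). \]
This function is continuous on $\C$, harmonic off $\Lambda_\infty$ and zero on
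$\Lambda_\infty$. We show that it vanishes identically.

\emph{Behavior at infinity.} The set $\Lambda_0$ is empty, a half line or
$\R$. Outside a large disk it coincides with $\Lambda_\infty$, so there $v$ is
harmonic off $\Lambda_0$ and zero on $\Lambda_0$.

If $\Lambda_0$ is empty, B\^ocher's theorem gives $v=c_1\log|\zeta|+v_1$, with
$c_1\ge0$ and $v_1$ harmonic at infinity. Then $\Psi=\lambda v-c_1+o(1)$, and
$v\to\infty$ unless $c_1=0$.

In the other two cases let $\omega=(\pm\zeta)^\theta$, with $\theta=\frac12$
for a half line and $\theta=1$ for $\R$. For large $|\omega|$, the function
$v$ is non-negative and harmonic in $\IM\omega>0$ and vanishes for real
$\omega$. Expand it in a sine series in $\phi=\arg\omega$. Since
$|\sin k\phi|\le k\sin\phi$, the $k$-th coefficient is bounded by $k$ times
the first, which is $\Ord(|\omega|)$. Therefore $v=c_1\IM\omega+v_1$, with
$c_1\ge0$ and $v_1$ harmonic and zero at $\omega=\infty$. Then
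$\Psi=(\lambda-\theta)c_1\IM\omega+o(1)$.

In all cases $\liminf_{\zeta\to\infty}\Psi\ge0$. By the minimum principle,
$\Psi\ge0$ on $\C$.

\emph{Behavior at the degenerate point.} We have
$G_\infty=\Ord(|\zeta-x_\infty|)$ and $W_\infty=\Ord(|\zeta-x_\infty|^2)$. So
for small $s>0$,
\[ \Psi(x_\infty+\i s)=\pm x_\infty\IM G_\infty(x_\infty+\i s)+\Ord(s^2). \]
If $b_\infty$ vanishes at $x_\infty$ to order at least three, this is
$\Ord(s^{3/2})$. If the order is two, then $G_\infty$ extends holomorphically
to a neighborhood of $x_\infty$, and $G_\infty'(x_\infty)$ is imaginary because
$\RE G_\infty\ge0$ on the axis. Then the expression is $\Ord(s^2)$. In both
cases Hopf's lemma forces $\Psi\equiv0$.

Thus $W_\infty$ is homogeneous, and $b_\infty=c\zeta^m$. But $b_\infty$ has a
zero on the unit circle, a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{t-local}}
By Lemma~\ref{l-stable}, $z_0$ is a singular point of $u$. Move it to the
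origin, rotate as in (O2), and replace $f$ by $f(rz)/f(0)$ and each solution
$v$ by $v(rz)/(r^2f(0))$. By (O1), the second derivatives on $\bar B_1$ are
bounded by a constant $M$ independent of $j$ and of small $r$. Fix $r$ small
enough. Then $f$ is as in Section~\ref{s-transform}, and $u$ and all $u_j$
with $j$ large are normalized, with the same $P$.

Let $W(\xi)=\frac12(L(\xi)+L(\bar\xi))$. By \eqref{e-dL},
$\d W=-\IM(G\d\xi)$ with
\[ G=2\big(F(\xi,\eta)-F(\xi,\eta^*)\big)=Ag,\qquad
A=2\int_{-1}^1f(\xi,\alpha+sg)\d s. \]
The integral is even in $g$, so it is a holomorphic function of $\xi$,
$\alpha$ and $\beta$, real when these are real. Hence $A$ is holomorphic on
$B_{1/3}$, and it is positive on the axis since $A=4+\Ord(\eps)$. By
Proposition~\ref{p-quadratic} and Lemma~\ref{l-L}, $W$ is a thin solution with
$b=A^2\beta$, and $0$ is degenerate. In the same way $u_j$ gives a thin
solution $W_j$ for which $\RE z_j$ is degenerate.

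By \eqref{e-H}, $X_j\to X$ uniformly. The uniqueness in Lemma~\ref{l-inverse}
then gives $Z_j\to Z$ pointwise off the axis. The functions $b_j$ are
uniformly bounded, so $b_j\to b$ locally uniformly by Vitali's theorem. By
Proposition~\ref{p-order}, $L_j-L$ does not change sign on $B_{1/5}$, and
neither does its even part $W_j-W$. Proposition~\ref{p-thin} shows that this
even part is zero for large $j$. Hence $L_j=L$ on $B_{1/5}$, and $u_j=u$ on
$B_{1/6}$ by Proposition~\ref{p-order}. \qed

\subsection{Monotone families}\label{s-families}
\begin{cor}\label{c-family}
Let $I\subset\R$ be infinite, and let $(u_t)_{t\in I}$ be a locally bounded
family of solutions on $U$, monotone in $t$. Suppose that each $u_t$ has a
singular point $z_t$ in a fixed compact subset of $U$. Then there are $s<t$ in
$I$ such that $u_s=u_t$ on an open set containing $z_s$ and $z_t$.
\end{cor}
\begin{proof}
Choose a strictly monotone sequence in $I$ along which $z_t$ converges. The
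corresponding solutions converge monotonically, and locally uniformly by (O1).
Apply Theorem~\ref{t-local}.
\end{proof}

\noindent{\it Example.} The Hele-Shaw flow of \cite{FRS} is given by
$u_t\ge0$, $u_t=t$ on a compact set $E\subset\C$, and
$\Delta u_t=\chi_{\{u_t>0\}}$ off $E$. We take $u_t$ continuous with compact
support. Let $s<t$. Then $u_s\le u_t$ by comparison. The boundary of each
component of $\{u_s>0\}\setminus E$ meets $E$, by the maximum principle, so
the harmonic function $u_t-u_s$ is positive on it. For $0<t'\le t\le t''$ the
free boundaries lie in the compact set
$\operatorname{supp}u_{t''}\cap\{u_{t'}=0\}$, which is disjoint from $E$. By
Corollary~\ref{c-family}, \emph{the flow has only finitely many singular times
in $[t',t'']$.}

\section{Analytic potentials}\label{s-analytic}
We now prove Theorem~\ref{t-analytic}. Call $t\in(0,\tau)$ \emph{exceptional}
if $u_t=Q-\hat Q_t$ has a singular point $z_t$ in $D_\tau\cap\overline{O_t}$.
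By Lemma~\ref{l-mass} the family $u_t$ is monotone and bounded. If there were
infinitely many exceptional values, Corollary~\ref{c-family} would give two of
them, $s<t$, with $u_s=u_t$ near $z_t$. This is impossible, since $u_s>u_t$ on
$D\cap O_t$.

Let $t<\tau$ be non-exceptional. The zeros of $u_t$ in $\inn D\setminus D_t$
form a null set. Hence they are singular points, and each $z\in\partial O_t$
is a free boundary point. Such a point $z$ is then regular. Near $z$, the set
$K_t$ is the closed side of an analytic arc, so it coincides with $D_t$, and
the other side lies in $O_t$. Thus $\partial O_t$ is a compact analytic
one-dimensional submanifold of $\C$, that is, a finite union of disjoint
analytic Jordan curves.

Suppose finally that $u_t(z)=0$ for some $z\in D\cap O_t$. Then
$z\notin D_\tau$, since $t$ is not exceptional. Let $O\subset O_t$ be the
component of $\C\setminus D_\tau$ containing $z$. The non-negative harmonic
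function $\hat Q_\tau-\hat Q_t$ vanishes at $z$, hence on $\overline O$. So
$O$ is bounded, and $u_t=u_\tau=0$ on $\partial O\subset D_\tau$. The
connected unbounded set $O_t$ meets $\partial O$. This gives a singular point
in $D_\tau\cap O_t$, a contradiction. \qed

\section{Polynomial potentials}
In this section $Q$ is given by \eqref{e-Q}, and we prove
Theorem~\ref{t-main}.

If $\deg p\ge3$, then $Q$ has finitely many critical points, since
$\bar z=p'(z)$ implies the non-trivial polynomial equation
$z=\bar p'(p'(z))$. Here $\bar p$ has the conjugate coefficients. If
$\deg p\le2$, the critical set is a point or a line of absolute minima, and a
line is excluded because it would meet $\partial D$. So in all cases the
absolute minima are finite in number and are isolated critical points. By (P1)
and Lemma~\ref{l-mass}, any neighborhood of them contains $D_t$ and $K_t$ for
small $t$. In particular $T>0$.

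\subsection{The components of the droplet}
Let $t<T$. Then $\C\setminus D_t$ is connected. Indeed, on a bounded component
the function $Q-\hat Q_t$ would be strictly subharmonic with boundary values
zero, hence negative. But the points of this component near its boundary
belong to $D$. So $O_t=\C\setminus D_t$, and Lemma~\ref{l-mass} gives
\begin{equation}\label{e-inclusion}
K_t\subset D_\tau\subset\inn D\qquad(t<\tau<T).
\end{equation}

Let $\Sigma$ be the set of $t\in(0,T)$ for which $u_t$ has a singular point.
By \eqref{e-inclusion}, $\Sigma\cap(0,\tau)$ is the exceptional set of
Section~\ref{s-analytic}, so it is finite for every $\tau<T$. For
$t\notin\Sigma$ we have $K_t=D_t$, and this set is a finite union of disjoint
closed analytic Jordan domains. As $f=1$, part (i) follows from (P4). The size
of $\Sigma$ is bounded in Section~\ref{s-count}.

\begin{lemma}\label{l-components}
If $s<t$ lie in the same interval of $(0,T)\setminus\Sigma$, then each
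component of $D_t$ contains exactly one component of $D_s$.
\end{lemma}
\begin{proof}
Fix $t\notin\Sigma$. Cover $\partial D_t$ by finitely many squares as in
Lemma~\ref{l-stable}, so small that the components of $D_t$, each enlarged by
its squares, remain disjoint. In the interior of each component choose a
compact connected set $A_i$ that contains the bottom edges of its squares and
the part of the component not covered by them.

Let $s$ be close to $t$, on either side. By continuity, $K_s$ lies in the
union of $D_t$ and the squares. By non-degeneracy it contains each $A_i$. By
Lemma~\ref{l-stable}, each point of $K_s$ in a square is joined within $K_s$
to the bottom edge. So $K_s$ has one component containing each $A_i$, and no
others. The inclusion between $K_s$ and $K_t$ thus induces a bijection of
components. The lemma follows since intervals are connected.
\end{proof}

Since $0\le u_s\le Q-\min_DQ$, every absolute minimum lies in all $K_s$, and
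by Lemma~\ref{l-mass} no other point does. For $t<\delta$, each component of
$D_t$ meets all $K_s$ by Lemma~\ref{l-components}. By compactness it contains
an absolute minimum. Distinct minima lie in distinct components for small $t$,
and hence for all $t<\delta$. No minimum lies on $\partial D_t$: for $s<t$ the
function $u_s-u_t$, positive and harmonic outside $D_t$, would vanish there
with its gradient, contrary to Hopf's lemma. This proves (ii).

\subsection{Polynomial curves}
For $t\notin\Sigma$ the Schwarz function
\[ S(z)=p'(z)+\frac1\pi\int_{D_t}\frac{\dd\zeta}{z-\zeta} \]
is holomorphic outside $D_t$. It equals $\bar z-\partial u_t=\bar z$ on
$\partial D_t$. The passage from $S$ to the conformal map is classical
\cite{AS}. Suppose that $D_t$ is connected, and let
$h(w)=rw+\sum_{j\ge0}a_jw^{-j}$, $r>0$, map $|w|>1$ conformally onto its
exterior. As the boundary is analytic, $h$ extends conformally across the unit
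circle, on which
\[ rw^{-1}+\sum_{j\ge0}\bar a_jw^j=S(h(w)). \]
The right side is holomorphic and $\Ord(|w|^n)$ for $|w|>1$. So $a_j=0$ for
$j>n$, and $\partial D_t$ is a polynomial curve. If it encircles the origin,
we compute its moments by replacing $\bar z$ with $S(z)=p'(z)+\Ord(1/z)$ and
moving the contour to infinity. The result is $t_1,\dots,t_{n+1},0,\dots$

Conversely, let $\gamma$ be an analytic Jordan curve encircling $0$ with these
moments, and let $A$ be the closed domain it bounds, of area $\pi t$. Set
\[ \Pi_A(z)=\frac2\pi\int_A\log|z-\zeta|\dd\zeta. \]
By the Cauchy--Pompeiu formula, in $\inn A$ we have
\begin{equation}\label{e-constant}
\partial(Q-\Pi_A)(z)=\frac1{2\pi\i}\oint_\gamma
\frac{\bar\zeta\d\zeta}{\zeta-z}-p'(z)=0,
\end{equation}
as one sees by expanding at $z=0$. So the $C^1$ function $Q-\Pi_A$ is constant
on $A$. Outside $A$ its Laplacian is $4$. By uniqueness for the Cauchy problem
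on the analytic curve $\gamma$, just outside $\gamma$ it exceeds that constant
by $(2+o(1))\operatorname{dist}(z,\gamma)^2$. By (P2), $A$ is the droplet of
mass $t$ for a small closed neighborhood $D'$ of $A$ in place of $D$.

Assume now that $0$ is the only absolute minimum, that $t<\delta$ and that
$\gamma\subset\inn D$. We take $D'\setminus A\subset D$. Let
$J=\{s\in(0,t]\mid D_s\subset A\}$. By (P3) this is an interval, and it
contains all small $s$. It is closed in $(0,t]$, because
$\mu_s(\C\setminus A)\le s-s'$ for $s'\in J$, $s'<s$.

We claim that it is also open. If $s\in J$, then $K_s=D_s\subset A$, and by
continuity $D_{s'}\subset\inn D'$ for $s'$ near $s$. It thus suffices to show
that $D_{s'}\subset\inn D'$ and $s'\le t$ imply $D_{s'}\subset A$. Consider
the closure $D''$ of $\inn D\cap\inn D'$. Since $D_{s'}\subset D''\subset D$,
the measure $\mu_{s'}$ is also the equilibrium measure of mass $s'$ on $D''$.
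Let $V=\Pi_A+\mathrm{const}$ be normalized so that $V=Q$ on $A$. The function
$\hat Q_{s'}-V$ is subharmonic off $A$ and bounded above at infinity. It
equals $-u_{s'}\le0$ on $\gamma\subset D$. Hence $\hat Q_{s'}\le V<Q$ on
$D''\setminus A$, so that $D_{s'}\subset A$, as claimed. Therefore $t\in J$.
The sets $D_t\subset A$ have the same area, so they are equal.

For an arbitrary curve $\gamma$ as above, \eqref{e-constant} gives
\[ |\partial Q(z)|\le\frac1\pi\int_A\frac{\dd\zeta}{|z-\zeta|}\le2\sqrt t,
\qquad z\in A. \]
The set $A$ is connected and contains the isolated critical point $0$. It
therefore lies in any given neighborhood of $0$ once $t$ is small. This
completes the proof of (iii). The same estimate shows that a minimum is
needed.

\begin{proposition}\label{p-converse}
Let $t_1=0$ and $\deg p\ge3$. Analytic Jordan curves encircling $0$, with
moments $t_1,\dots,t_{n+1},0,\dots$ and arbitrarily small area, exist if and
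only if $0$ is a local minimum of $Q$.
\end{proposition}
\begin{proof}
Critical points are isolated, so a local minimum is strict, and
Theorem~\ref{t-main}\,(iii) applies to a small disk $D$. Conversely, for small
area the origin is the only critical point of $Q$ in $A$. By the minimum
principle, $\Pi_A$ attains its minimum over $\C$ at a point of $A$. By
\eqref{e-constant} this is a critical point of $Q$, hence the origin. So $0$
minimizes $Q$ on $A$.
\end{proof}

\noindent{\it Example.} Let $p(z)=t_2z^2-z^4$ with $t_2$ real, and
$D=\bar B_{1/4}$. Then
\[ Q=(1-2t_2)x^2+2x^4+y^2(1+2t_2-12x^2+2y^2). \]
For $t_2=\frac12$ the origin is the only minimum and is degenerate. This case
is excluded in \cite{EF} and is solved explicitly in \cite{EE}. Fix a small
$t$ for it. If $t_2$ is slightly larger than $\frac12$, there are two minima,
so the droplet starts with two components. At the fixed value of $t$ it is
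still connected, by the argument of Lemma~\ref{l-components}, because $u_t$
depends continuously on $Q$ by (P1). So $\Sigma$ need not be empty.

\subsection{The number of critical values}\label{s-count}
We first recall why droplets have bounded algebraic complexity \cite{G}. Let
$t\notin\Sigma$. The Schottky double of $O_t\cup\{\infty\}$ is a compact
Riemann surface. The functions $z$ and $S$ extend to it meromorphically, as
$\overline{S(z)}$ and $\bar z$ on the back side. Each is non-constant with at
most $n+1$ poles, so they satisfy a non-trivial polynomial relation of degree
at most $n+1$ in each variable. Hence $\partial D_t$ lies in the zero set of a
non-zero real polynomial of degree at most $2n+2$, and $D_t$ is the closure of
a union of components of the complement of this zero set. By cylindrical
decomposition, with the coefficients as parameters, there is a semialgebraic
family $(A_\sigma)$ of compact sets, depending only on $n$, which contains all
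these droplets for all $p$ and $D$.

We use three results on o-minimal structures.
\begin{enumerate}
\item[(a)] Let a function of $(\sigma,\zeta)$ be a finite sum of finite
products of globally subanalytic functions and logarithms of positive globally
subanalytic functions. If it is integrable in $\zeta$ for each $\sigma$, then
its integral is a function of $\sigma$ of the same form \cite{CM}.
\item[(b)] The structure $\R_{\mathrm{an},\exp}$, in which such functions are
definable, is o-minimal \cite{DM}.
\item[(c)] In an o-minimal structure, the sets of a definable family have a
bounded number of connected components \cite[Chapter 3]{vdD}.
\end{enumerate}
By (a), the area of $A_\sigma$ and the potential $\Pi_{A_\sigma}(z)$ are
definable functions of $(\sigma,z)$. Let $J(p,\sigma_0)$ be the set of $t>0$
for which there exists $\sigma$ such that
\begin{itemize}
\item $A_\sigma$ has area $\pi t$ and is a union of closed disks of positive
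radius;
\item $A_\sigma$ is exactly the set of points of $A_{\sigma_0}$ at which
$Q-\Pi_{A_\sigma}$ attains its minimum over $A_{\sigma_0}$.
\end{itemize}
These are first-order conditions. By (b) and (c), $J(p,\sigma_0)$ has at most
$C(n)$ components, for a number $C(n)$ depending only on $n$.

Take $\tau\in(0,T)\setminus\Sigma$, and $\sigma_0$ with
$A_{\sigma_0}=D_\tau$. We claim that
\[ J(p,\sigma_0)\cap(0,\tau)=(0,\tau)\setminus\Sigma. \]
If $t<\tau$ is not in $\Sigma$, then $A_\sigma=D_t$ satisfies the conditions.
Conversely, let $\sigma$ satisfy them for some $t<\tau$. By (P2),
$\pi^{-1}\chi_{A_\sigma}\dd z$ is the equilibrium measure of mass $t$ on
$D_\tau$. So is $\mu_t$, and the two coincide. By \eqref{e-inclusion} it
follows that $K_t=A_\sigma$. A union of disks has no point of density zero, so
$t\notin\Sigma$.

The finite set $\Sigma\cap(0,\tau)$ therefore has fewer than $C(n)$ elements.
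Letting $\tau\to T$ completes the proof of Theorem~\ref{t-main}. \qed

\section{Discussion}
As long as the eigenvalues stay away from the cut-off, the model passes
through a bounded number of phases, in each of which the droplet is smooth and
has fixed topology. With $k$ components, the boundary is parametrized by the
real ovals of a Riemann surface of genus $k-1$. Finer asymptotic results, such
as \cite{HW}, are usually proved assuming a smooth boundary and a strict
variational inequality. By Theorem~\ref{t-analytic}, on the outer side of the
droplet these two assumptions fail for only finitely many values of $t$.

Our proof gives no explicit value for $C(n)$. For $n\ge2$ a droplet has at
most $n-1$ components \cite{LM}, and one may ask whether $C(n)$ can be taken
polynomial in $n$. We say nothing about $t\ge T$, where the shape of $D$ comes
into play, or about points at which $\Delta Q$ vanishes. Finally, the
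transform of Section~\ref{s-transform} uses the analyticity of $\Delta Q$ in
an essential way, and it does not apply to potentials that are merely smooth.

\end{document}
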